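\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\YY}{\mathcal Y}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{Polynomial Complexity of Aubry Sets and Mather Measures associated to Typical Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dynamics on the invariant sets that weak KAM theory attaches to a Tonelli Lagrangian or to a twist map, in any dimension. Every smooth flow on a closed manifold occurs as a system of minimizing orbits. We show that adding a typical $C^r$ potential leaves only dynamics of {\it polynomial complexity}, in all cohomology classes at once.

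More precisely, each Aubry set has dictionaries of at most $T^D$ orbit segments of length $T$, and every one of its orbits is shadowed by a dictionary entry for infinitely many $T$. Each Mather measure gives mass at least $T^{-D}$, for infinitely many $T$, to the dynamical ball of length $T$ around almost every point. For all large $T$, the number of distinguishable segments is at most $\exp(C\sqrt{T\log T})$, and it is polynomial when recurrence is Diophantine. No hyperbolicity is assumed. For $C^\infty$ potentials, the first two statements hold with $D$ replaced by any function tending to infinity. The polynomial order cannot be lowered.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how complicated the minimizing dynamics of a deterministic {\it Kantorovich operator} can be. Bowles and Ghoussoub \cite{BG} (see also \cite{Gh}) attach a Ma\~n\'e constant, Mather measures and an Aubry set to a large class of such operators. Their model is the theory of Mather \cite{Mat} and Fathi \cite{Fa}, in the mass transport form given to it by Bernard and Buffoni \cite{BB}. Even in that model, existence says little about what these objects look like.

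Let $M$ be a closed connected Riemannian manifold of dimension $n$ and first Betti number $b$. We fix either a Tonelli Lagrangian on $M$, or a twist map on $M=\mathbb T^n$; Section 2 has the details. A path $\gamma$ from $\gamma^-$ to $\gamma^+$ has a duration $t(\gamma)$, an action $A(\gamma)$, a homological displacement $\rho(\gamma)\in\R^b$, and an occupation measure $m_\gamma$ of mass $t(\gamma)$. Given a cohomology class $a\in\R^b$ and a potential $V\in C^2(M)$, set
\[
A_{a,V}(\gamma)=A(\gamma)-a\cdot\rho(\gamma)+\int_MV\,dm_\gamma .
\]
The corresponding backward Kantorovich operators are
\[
\mathsf T_tg(x)=\sup\big\{g(\gamma^+)-A_{a,V}(\gamma);\ \gamma^-=x,\ t(\gamma)=t\big\}.
\]
A {\it weak KAM solution} is a function $u\in C(M)$ with $\mathsf T_tu+ct=u$ for all $t>0$, where $c=c(a,V)$ is the Ma\~n\'e constant. It satisfies
\begin{equation}\label{dom}
u(\gamma^+)-u(\gamma^-)\le A_{a,V}(\gamma)-c\,t(\gamma)\quad\hbox{for every path }\gamma .
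\end{equation}
Write $\Phi^t$ for the Euler--Lagrange dynamics on phase space.

\begin{defn}\rm
A {\it calibrated set} for $(a,V)$ is a compact $\Phi$-invariant set $X$ all of whose orbit segments give equality in (\ref{dom}), for one and the same weak KAM solution $u$.
\end{defn}

The Aubry set is calibrated, and its invariant probabilities are the Mather measures. For twist maps of the annulus, these measures live on periodic orbits, invariant circles or cantori \cite{AL,Mat0}. Their dynamics is then governed by a rotation. In higher dimension, Ma\~n\'e's Lagrangian $\frac12|v-Y(x)|^2$ realizes the flow of an arbitrary vector field $Y$ as a calibrated set. A general structure theorem can therefore hold only for typical potentials.

Ma\~n\'e \cite{Man} proved that a generic potential has a unique Mather measure in a class fixed in advance, and asked whether that measure is periodic. Most progress on his question uses perturbations that are small in $C^2$: see Contreras--Figalli--Rifford \cite{CFR} on hyperbolicity for surfaces, and the recent preprints \cite{C2a,C2b}. Periodicity cannot hold in all classes, because of irrational rotation vectors. The basic result valid for all classes is due to Bernard and Contreras \cite{BC}: generically, each class has at most $1+b$ ergodic Mather measures. Bernard \cite{Be} extended it to prevalent potentials. These two theorems count the ergodic measures, but do not restrict the dynamics of any one of them.

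In ergodic optimization, one expects typical optimizing measures to have low complexity \cite{Bo}. This is supported by the work of Morris \cite{Mo}, Contreras \cite{Co}, Gao--Shen \cite{GS}, Gao--Shen--Zhang \cite{GSZ} and Hao--Koval--Li \cite{HKL}. There, the underlying map is fixed and is expanding or symbolic. In the Lagrangian problem, the dynamics moves with the potential and may have no hyperbolicity at all.

To measure complexity, consider for $z\in X$ and $T\in\N$ the dynamical ball
\[
B_T(z)=\big\{z'\in X;\ d(\Phi^tz,\Phi^tz')\le 1/T\hbox{ for }0\le t\le T\big\}.
\]
Let $N_T(X)$ be the least number of such balls needed to cover $X$. Polynomial growth rates of quantities of this kind are the subject of slow entropy theory \cite{KKW}. A Borel subset of $C^r(M)$ is {\it prevalent} \cite{HSY} if some compactly supported probability on $C^r(M)$ gives full measure to each of its translates. Prevalent sets are dense. Here is our main result.

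\begin{thm}\label{main}
Let $2\le r<\infty$ be an integer. There exist $D=D(n,b,r)$ and a prevalent set of potentials $V\in C^r(M)$ such that, for every $a\in\R^b$ and every calibrated set $X$ for $(a,V)$, the following hold:
\begin{enumerate}
\item There are sets $\DD_T\subset X$ with $\#\DD_T\le T^D$ such that, for every $z\in X$, there are infinitely many $T$ for which $z$ or $\Phi^{-T}z$ belongs to $\bigcup_{y\in\DD_T}B_T(y)$.
\item If $\mu$ is an invariant probability on $X$, then for $\mu$-almost every $z$,
\[
\mu(B_T(z))\ge T^{-D}\quad\hbox{for infinitely many }T.
\]
\item There is $C>0$ such that $N_T(X)\le\exp(C\sqrt{T\log T})$ for all large $T$.
\item If there are $\kappa,\theta>0$ with $d(\Phi^tz,z)\ge\kappa t^{-\theta}$ for all $z\in X$ and $t\ge1$, then $N_T(X)\le T^{D(1+\theta)}$ for all large $T$.
\end{enumerate}
\end{thm}

Assertion (1) says that every minimizing orbit has arbitrarily long pieces, starting or ending at time $0$, that can be encoded with $O(\log T)$ bits. We also obtain a generic version and a smooth version.

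\begin{thm}\label{smooth}
\begin{enumerate}
\item For $2\le r<\infty$, assertions (1) and (2) of Theorem \ref{main} hold for a residual set of potentials in $C^r(M)$.
\item Let $\omega:\N\to(0,\infty)$ tend to infinity. There is a subset of $C^\infty(M)$, both residual and prevalent, on which assertions (1) and (2) hold with $D$ replaced by $\omega(T)$.
\end{enumerate}
\end{thm}

In particular, all the Aubry sets of these potentials have zero topological entropy. The theorems also exclude intermediate behaviour, such as dynamical balls of mass $\exp(-T^{\varepsilon})$ at all large times.

The polynomial bounds (1) and (2) are obtained along a sequence of times that depends on the orbit. Outside the Diophantine case (4), we do not know whether $N_T(X)$ is polynomial for all $T$. We have not tried to optimize $D$, and our results do not decide Ma\~n\'e's periodicity question.

In Section 3, we use the concavity of the least action as a function of the potential. This idea, and the count of parameters that goes with it, come from \cite{Man,BC,Be}. We make it quantitative and include the endpoints of the paths among the parameters. For a typical potential, all almost minimizers of a given boundary problem then lie near boundedly many of them.

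In Section 4, we draw two consequences for calibrated orbits. First, all sufficiently precise loops of duration at most $T$ pass near a set of $O(T)$ points, which we call {\it landmarks}. Secondly, a segment without loops is determined by its approximate endpoints, up to boundedly many choices.

In Section 5, we combine these facts. Each orbit has scales at which a long window is free of loops, while much more precise loops occur on both sides of it within polynomial time. These loops provide landmarks, which in turn identify the window.

In Section 6, we complete the proofs, treat Ma\~n\'e sets, and show that the exponent $D$ cannot be smaller than $1$ for twist maps of the annulus.

\section{Transfers associated to Lagrangians and twist maps}

\subsection{The two basic examples}

\noindent{\bf Example 2.1: Tonelli Lagrangians}

Let $L\in C^2(TM)$ be superlinear, with positive definite Hessian in the fibres. Time runs in $\R$, and $\Phi^t$ is the Euler--Lagrange flow of $L+V$ on $TM$. A path is a Lipschitz curve $\gamma:[s,t]\to M$, and its {\it speed} is its Lipschitz constant. We let $m_\gamma$ be the image of Lebesgue measure under $\gamma$, and set
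\[
A(\gamma)=\int_s^tL(\gamma,\dot\gamma),\qquad \rho(\gamma)=\Big(\int_\gamma\theta_j\Big)_{1\le j\le b}.
\]
Here the smooth closed forms $\theta_j$ represent a basis of $H^1(M,\R)$. They are scaled so that $|\rho(\gamma)|$ is at most the length of $\gamma$.\medskip

\noindent{\bf Example 2.2: Twist maps}

Let $M=\mathbb T^n$, and let $G\in C^2(\R^n\times\R^n)$ be invariant under the diagonal action of $\Z^n$ and superlinear in $y-x$. Assume that $y\mapsto\partial_1G(x,y)$ and $x\mapsto\partial_2G(x,y)$ are diffeomorphisms of $\R^n$. Time runs in $\Z$, and $\Phi$ is the twist map generated by $G(x,y)+V(x)$. A path is a sequence $(x_s,\dots,x_t)$ in $\R^n$, taken modulo $\Z^n$. Its speed is $\max_j|x_{j+1}-x_j|$, and
\[
A(\gamma)=\sum_{s\le j<t}G(x_j,x_{j+1}),\qquad \rho(\gamma)=x_t-x_s,\qquad m_\gamma=\sum_{s\le j<t}\delta_{x_j}.
\]
The endpoints and the measure $m_\gamma$ are viewed on $\mathbb T^n$.\medskip

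We treat both examples together; in the second, all time intervals consist of integers. The {\it trace} $|\gamma|$ of a path is the support of $m_\gamma$.

\subsection{Calibrated sets as Lipschitz graphs}

We need only two classical facts.
\begin{enumerate}
\item Weak KAM solutions exist and are Lipschitz.
\item (Graph theorem.) The projection of a calibrated set to $M$ is injective and has a Lipschitz inverse.
\end{enumerate}
See \cite{Mat,Fa} for Example 2.1 and \cite{GT} for Example 2.2. In both cases, (2) holds for the following reason. At a point of a calibrated orbit, $u$ is touched from above and from below by functions of bounded $C^2$ norm. Hence $Du$ exists at these points and is Lipschitz on the set they form, and it determines the orbit.

Given a calibrated set $X$, let $Z\subset M$ be its projection. Write $x_t$ for the projected orbit of $x\in Z$, and $x[s,t]$ for its segments, regarded as paths. We can fix $\Lambda\ge2$ bounding $|a|$, $|c|$, the speed of these paths, and the Lipschitz constants of $u$ and of the lift $Z\to X$, in such a way that also
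\begin{equation}\label{lip}
d(x_t,y_t)\le\Lambda\,d(x,y)\qquad(x,y\in Z,\ |t|\le1).
\end{equation}

\section{Almost minimizing paths for a random potential}

\subsection{Approximate superdifferentials of concave functions}

The following is a quantitative form of the familiar bound on the singular set of a concave function \cite{AAC}. It is proved by Alexandrov's method of counting slopes.

\begin{lem}\label{concave}
Let $F:\R^h\to\R$ be concave, with all its supergradients in $[0,H]^h$, and let $\varepsilon,R>0$. Let $E$ be the set of $s\in\R^h$ for which there is a closed ball $B$ of radius $R$ such that
\[
F(s+s')\le F(s)+q\cdot s'+\varepsilon\qquad\hbox{for all }q\in B,\ s'\in\R^h .
\]
Then $E$ has Lebesgue measure at most $C_h(H\varepsilon/R^2)^h$.
\end{lem}

\pf Let $s\in E$, and let $q_s$ be the centre of the corresponding ball. Optimizing over the ball gives $F(s+s')\le F(s)+q_s\cdot s'-R|s'|+\varepsilon$. If $|q-q_s|\le R/2$, then
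\[
F(s+s')-q\cdot s'\le F(s)-\tfrac R2|s'|+\varepsilon .
\]
So $F-\langle q,\cdot\rangle$ attains its maximum, and all its maximizers lie within $2\varepsilon/R$ of $s$. In particular, $q$ is a supergradient, so $q\in[0,H]^h$. Moreover, points of $E$ that are more than $4\varepsilon/R$ apart have disjoint balls $\bar B(q_s,R/2)$. It follows that $E$ is covered by $C_h(H/R)^h$ closed balls of radius $4\varepsilon/R$. \epf

\subsection{Independent almost minimizers}

Fix $r\ge2$ and set
\begin{equation}\label{const}
k=2n+b+3,\qquad K=3k(9k+r),\qquad \eta_i=2^{-K^i},\qquad\delta_i=\eta_{i+1}^{1/2}.
\end{equation}
Thus $\eta_{i+1}=\eta_i^K$. We only use indices for which $4\eta_i$ is less than the injectivity radius of $M$.

Let $P_i$ be a maximal $\eta_i$-separated subset of $M$, so that $\#P_i\le C\eta_i^{-n}$. For $p\in P_i$, choose a smooth function $\phi_p:M\to[0,1]$ that equals $1$ on $B(p,2\eta_i)$, vanishes outside $B(p,4\eta_i)$, and satisfies $\|\phi_p\|_{C^r}\le C_r\eta_i^{-r}$. Taking independent uniform variables $t_p\in[0,1]$, define the random potential
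\begin{equation}\label{xi}
\xi_i=\eta_i^{r+n+1}\sum_{p\in P_i}t_p\phi_p,\qquad\hbox{so that }\|\xi_i\|_{C^r}\le C_r\eta_i .
\end{equation}

Write $\eta=\eta_i$. Call a path {\it admissible} if its duration lies in $[1,\eta^{-2}]$ and its speed is at most $\eta^{-1}$. A {\it boundary problem} is a tuple $\pi=(a,e,x,y)$ or $\pi=(a,e)$, where $a\in\R^b$, $e\in\R$, $|a|,|e|\le\eta^{-1}$ and $x,y\in M$. In the two cases we set, respectively,
\[
\Delta_\pi(\gamma)=d(\gamma^-,x)+d(\gamma^+,y),\qquad \Delta_\pi(\gamma)=d(\gamma^-,\gamma^+).
\]
For $V\in C(M)$, define
\[
J_{\pi,V}(\gamma)=A_{a,V}(\gamma)-e\,t(\gamma)+\eta^{-1}\Delta_\pi(\gamma),\qquad
F_\pi(V)=\inf\{J_{\pi,V}(\gamma);\ \gamma\hbox{ admissible}\}.
\]
The function $F_\pi$ is finite, concave, nondecreasing, and $\eta^{-2}$-Lipschitz for the uniform norm. An admissible path $\gamma$ is an {\it $\varepsilon$-minimizer} if $J_{\pi,V}(\gamma)\le F_\pi(V)+\varepsilon$.

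\begin{defn}\rm
A finite sequence of paths is {\it $\eta$-independent} if the trace of each one, after the first, contains a point at distance at least $5\eta$ from the traces of all the preceding ones.

We let $\OO_i$ be the interior, in $C(M)$, of the set of potentials for which no boundary problem has $k$ paths that are $\eta_i$-independent $\eta_i^{K/3}$-minimizers.
\end{defn}

\begin{prop}\label{random}
If $\eta_i$ is smaller than a constant depending only on $M$ and $b$, then
\[
\mathbb P(V_0+\xi_i\notin\OO_i)\le\eta_i\qquad\hbox{for every }V_0\in C(M).
\]
\end{prop}

\pf Set $\eta=\eta_i$, $\varepsilon=\eta^{K/3}$ and $h=k-1$. A boundary problem has at most $h-1$ real parameters. The constants $C$ below depend only on $M$ and $b$.

Admissible paths satisfy $|\rho(\gamma)|\le\eta^{-3}$. So moving each of $a,e,x,y$ by at most $\varepsilon\eta^4$ changes $J_{\pi,V}$ by at most $\varepsilon/2$. Fix a net of boundary problems with this mesh. It has at most $C(\varepsilon\eta^5)^{-(h-1)}$ elements.

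Suppose $V\notin\OO_i$. Some potential within $\varepsilon\eta^2/2$ of $V$ then has $k$ independent $\varepsilon$-minimizers $\gamma_0,\dots,\gamma_h$ for some boundary problem. These paths are $2\varepsilon$-minimizers for $V$. They are therefore $3\varepsilon$-minimizers for $V$ and some $\pi$ in the net.

For $1\le l\le h$, let $z_l\in|\gamma_l|$ be given by independence, and choose $p_l\in P_i$ within $\eta$ of $z_l$. The function $\phi_{p_l}$ vanishes on $|\gamma_j|$ for $j<l$, and equals $1$ on $B(z_l,\eta)$. The bounds on speed and duration give $\int\phi_{p_l}\,dm_{\gamma_l}\ge\eta^2$. In particular, the $p_l$ are distinct. Consider the vectors
\[
q_j=\Big(\int\phi_{p_l}\,dm_{\gamma_j}\Big)_{1\le l\le h}\in[0,\eta^{-2}]^h,\qquad0\le j\le h .
\]
We have $q_0=0$, and $q_1,\dots,q_h$ form a triangular matrix. The simplex they span has volume at least $\eta^{2h}/h!$ and surface area at most $C\eta^{-2(h-1)}$. It thus contains a closed ball $B$ of radius $R=\eta^{4h}$. Testing $F_\pi$ on the paths $\gamma_j$ and taking convex combinations, we get
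\begin{equation}\label{event}
F_\pi\Big(V+\sum_ls'_l\phi_{p_l}\Big)\le F_\pi(V)+q\cdot s'+3\varepsilon\qquad(q\in B,\ s'\in\R^h).
\end{equation}

Now fix $\pi$ and distinct points $p_1,\dots,p_h$. The existence of such a ball $B$ is a closed condition on $V$. Condition on all the variables $t_p$ other than $t_{p_1},\dots,t_{p_h}$. The remaining coefficients in (\ref{xi}) are uniformly distributed on a cube of side $\eta^{r+n+1}$. By Lemma \ref{concave} with $H=\eta^{-2}$, the probability that $V_0+\xi_i$ satisfies (\ref{event}) for some $B$ is at most
\[
C\big(\varepsilon\,\eta^{-2-8h-(r+n+1)}\big)^h .
\]
Sum over the net and over the at most $C\eta^{-nh}$ choices of the $p_l$. Since $2n\le h-2$, the total is at most $C\varepsilon\,\eta^{-h(9h+r+6)}$. By (\ref{const}), this is at most $C\eta^2$, hence at most $\eta$. \epf

\section{Calibrated segments with prescribed endpoints}

In this section and the next, we fix $(a,V)$ and a calibrated set, with projection $Z$ and constant $\Lambda$. {\it All indices $i$ and integers $T$ are assumed to exceed a threshold $i_*$ that depends only on $M,b,r$ and $\Lambda$.} In particular, every $\eta_i$-separated subset of $M$ has fewer than $\eta_i^{-n-1}$ points.

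A {\it $\zeta$-loop} is a segment $x[s,t]$ with $t-s\ge1$ and $d(x_s,x_t)\le\zeta$.

\subsection{Landmarks}

\begin{prop}\label{land}
Assume $V\in\OO_i$. Let $\YY$ be a family of orbit segments in $Z$ with durations in $[1,T]$, where $T\le\eta_i^{-2}$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] all members start within $\delta_i$ of a point $q$, and end within $\delta_i$ of a point $q'$;
\item[(b)] all members are $\delta_i$-loops.
\end{enumerate}
Then the following hold:
\begin{enumerate}
\item $\YY$ does not contain $k$ segments that are $\eta_i$-independent.
\item There is a set $S\subset Z$ with $\#S\le2kT$ such that, whenever $x[s,t]\in\YY$ and $s\le v\le t-1$, there is $v'\in[v-1,v]$ with $d(x_{v'},S)\le5\Lambda\eta_i$.
\end{enumerate}
\end{prop}

\noindent We call $S$ a set of {\it landmarks} for $\YY$.\medskip

\pf 1) Write $\eta=\eta_i$. Since $\Lambda\le\eta^{-1}$, the members of $\YY$ are admissible and $u$ is $\eta^{-1}$-Lipschitz.

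In case (a), take $\pi=(a,c,q,q')$. By (\ref{dom}), every path satisfies $J_{\pi,V}\ge u(q')-u(q)$. The members of $\YY$ give equality in (\ref{dom}), so they satisfy $J_{\pi,V}\le u(q')-u(q)+4\delta_i/\eta$.

In case (b), take $\pi=(a,c)$. Every path satisfies $J_{\pi,V}\ge0$, while the members of $\YY$ satisfy $J_{\pi,V}\le2\delta_i/\eta$.

Since $4\delta_i/\eta\le\eta^{K/3}$, all members are $\eta^{K/3}$-minimizers for a single boundary problem. The claim follows from $V\in\OO_i$.

2) Choose an independent sequence in $\YY$ of maximal length. Let $S$ consist of the points reached by its members at integer times after their start. Then $\#S\le(k-1)(T+1)$. By maximality, $x_v$ is within $5\eta$ of one of the chosen traces, hence of a point $y_\sigma$ with $y\in S$ and $0\le\sigma<1$. Apply (\ref{lip}) and take $v'=v-\sigma$. \epf

\subsection{Segments without loops}

Landmarks describe the set that a segment visits, but not the order of the visits. The next lemma recovers the order when there are no loops.

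\begin{lem}\label{fork}
Assume $V\in\OO_{i+1}$ and $T\le\eta_i^{-n-1}$. Let $\YY$ be a family of segments $x[0,t]$ with $2\le t\le T$, all starting within $\delta_{i+1}$ of $q$ and ending within $\delta_{i+1}$ of $q'$. Suppose that, for each member, $x[0,t+2]$ contains no $\eta_i$-loop. Call $x[0,t]$ and $y[0,t']$ companions if
\[
d(x_v,y_v)\le T^{-3}\quad\hbox{for }0\le v\le\min(t,t')-2 .
\]
Then there are fewer than $2^k$ members of $\YY$ such that every member is a companion of one of them.
\end{lem}

\pf Write $\zeta=\eta_i$ and $\eta=\eta_{i+1}$.

{\it Step 1.} Let $w[0,t]\in\YY$ and $v,v'\in[0,t]$, and suppose $\lambda:=d(w_v,w_{v'})\le\zeta$. We claim that
\begin{equation}\label{close}
|v'-v|\le2\Lambda\lambda/\zeta .
\end{equation}
As there are no $\zeta$-loops, $\sigma:=|v'-v|<1$. This settles the case of discrete time. Otherwise, assume $v'=v+\sigma>v$, and let $j=\lceil1/\sigma\rceil$. Then $1\le j\sigma<2$. By (\ref{lip}), we have $d(w_{v+l\sigma},w_{v+(l+1)\sigma})\le\Lambda\lambda$ for $0\le l<j$. Hence
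\[
\zeta<d(w_v,w_{v+j\sigma})\le j\Lambda\lambda\le2\Lambda\lambda/\sigma,
\]
which is (\ref{close}).

{\it Step 2.} Let $\gamma=x[0,t]$ and $\gamma'=y[0,t']$ belong to $\YY$. A {\it fork} for them is a pair $z\in|\gamma|$, $z'\in|\gamma'|$ such that no trace of a member of $\YY$ is at distance less than $5\eta$ from both $z$ and $z'$. We show that if there is no fork, then $\gamma$ and $\gamma'$ are companions.

Set $\beta=40\Lambda^3\eta/\zeta$, and note that $T\beta\le1$. For the integers $0\le j\le\min(t,t')-2$, we construct times $s_j$ with
\[
|s_j-j|\le j\beta,\qquad d(x_{s_j},y_j)\le10\Lambda\eta .
\]
Take $s_0=0$. Given $s_j$, with $j+1\le\min(t,t')-2$, consider $z=x_{s_j+1}\in|\gamma|$ and $z'=y_{j+1}\in|\gamma'|$. We have $d(z,z')\le10\Lambda^2\eta$. Since this pair is not a fork, some member of $\YY$ has points $w_v$ and $w_{v'}$ within $5\eta$ of $z$ and $z'$ respectively. Then $d(w_v,w_{v'})\le20\Lambda^2\eta$, so $|v'-v|\le\beta$ by (\ref{close}). Put $s_{j+1}=s_j+1+v'-v$. By (\ref{lip}),
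\[
d(x_{s_{j+1}},y_{j+1})\le d(z_{v'-v},w_{v'})+d(w_{v'},z')\le5\Lambda\eta+5\eta\le10\Lambda\eta ,
\]
and the construction continues. Consequently, for $0\le v\le\min(t,t')-2$,
\[
d(x_v,y_v)\le\Lambda(10\Lambda\eta+\Lambda T\beta)\le50\Lambda^5\zeta^{K-n-2}\le T^{-3}.
\]

{\it Step 3.} We show by induction on $l$ that any $2^l$ members of $\YY$, no two of which are companions, include $l+1$ segments that are $\eta$-independent. This is clear for $l=0$.

For $l\ge1$, take two of them, $\gamma$ and $\gamma'$, and a fork $(z,z')$. Each of the $2^l$ segments stays at distance at least $5\eta$ from $z$ or from $z'$. So $2^{l-1}$ of them avoid the same point, say $z$. These include $l$ independent segments, to which we append $\gamma$.

By Proposition \ref{land}(1), a subfamily with no two companions therefore has fewer than $2^{k-1}$ members. A maximal such subfamily has the required property. \epf

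Set $d_T(x,y)=\max_{0\le v\le T}d(x_v,y_v)$. For $E\subset Z$, let $N(E,T)$ be the least number of closed sets of $d_T$-diameter at most $T^{-2}$ that cover $E$. The lift of such a set lies in $B_T(z)$ for each of its points $z$.

\begin{cor}\label{window}
Assume $V\in\OO_{i+1}$ and $T\le\eta_i^{-n-1}$, and let $S\subset Z$ be finite. Let $E$ be the set of $x\in Z$ such that $x[0,T]$ contains no $\eta_i$-loop, and such that
\[
d(x_s,S),\ d(x_t,S)\le5\Lambda\eta_{i+2}\quad\hbox{for some }s\in[0,1],\ t\in[T-4,T-3].
\]
Then $N(E,T)\le(\#S)^2\,T^4$.
\end{cor}

\pf Note that $5\Lambda\eta_{i+2}\le\delta_{i+1}$. For each pair $(q,q')\in S^2$, apply Lemma \ref{fork} to the segments $x[s,t]$ whose endpoints are close to that pair, shifted so as to start at time $0$. To each $x\in E$, attach the pair $(q,q')$, a companion among the fewer than $2^k$ selected segments, and the value of $s$ up to $T^{-3}$. There are at most $(\#S)^2\,2^k(T^3+1)$ possible labels.

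Two points $x,x'$ with the same label satisfy $d(x_v,x'_v)\le(2+\Lambda)T^{-3}$ for $1\le v\le T-7$. By (\ref{lip}), we get $d_T(x,x')\le\Lambda^7(2+\Lambda)T^{-3}\le T^{-2}$. \epf

\section{The complexity of calibrated sets}

\subsection{Windows that lie between two precise loops}

Let $i\le T\le\eta_i^{-n-1}$, and set $T_1=T^{K^6}$. We denote by $E(i,T)$ the Borel set of points $x\in Z$ with the following two properties:
\begin{enumerate}
\item[a)] either $T=i$, or $x[0,T]$ contains no $\eta_i$-loop;
\item[b)] $x[-T_1,T_1]$ contains a $\delta_{i+3}$-loop that starts at a time $\le0$, and a $\delta_{i+3}$-loop that ends at a time $\ge T$.
\end{enumerate}

The precision $\eta_i$ may be much finer than any power of $1/T$. Even so, these windows can be counted polynomially in $T$.

\begin{prop}\label{count}
If $V\in\OO_{i+1}\cap\OO_{i+2}\cap\OO_{i+3}$, then
\[
N(E(i,T),T)\le T^{D-4},\qquad\hbox{where }D:=(2n+7)K^6 .
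\]
\end{prop}

\pf We first construct a set $S\subset Z$ with $\#S\le T_1^{n+3}$, such that the orbit of each $x\in E(i,T)$ comes within $5\Lambda\eta_{i+2}$ of $S$ at a time in $[0,1]$ and at a time in $[T-4,T-3]$. We distinguish two cases.\medskip

\noindent{\bf Case 1:} $2T_1>1/\eta_{i+2}$. Take for $S$ a maximal $\eta_{i+2}$-separated subset of $Z$. It has at most $(2T_1)^{n+1}$ points.\medskip

\noindent{\bf Case 2:} $2T_1\le1/\eta_{i+2}$. Apply Proposition \ref{land}(b), with index $i+3$, to the family of all $\delta_{i+3}$-loops of duration at most $2T_1$. This gives a set of landmarks $S_0$ with $\#S_0\le4kT_1$.

Let $x\in E(i,T)$. By property b), there are times $s\in[-T_1-1,0]$ and $t\in[T-2,T_1-1]$, and points $q,q'\in S_0$, such that
\[
d(x_s,q),\ d(x_t,q')\le5\Lambda\eta_{i+3}\le\delta_{i+2}.
\]
For each pair $(q,q')\in S_0^2$, apply Proposition \ref{land}(a), with index $i+2$, to all segments of duration in $[1,2T_1]$ whose endpoints are within $\delta_{i+2}$ of $q$ and $q'$. Let $S$ be the union of the resulting sets of landmarks. Then $\#S\le(4kT_1)^3\le T_1^{n+3}$. The required approaches to $S$ are obtained by taking $v=1$ and $v=T-3$ in Proposition \ref{land}(2).\medskip

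If $T>i$, Corollary \ref{window} now gives $N(E(i,T),T)\le T_1^{2n+6}T^4\le T^{D-4}$.

If $T=i$, choose $s\in[0,1]$ and $q\in S$ with $d(x_s,q)\le5\Lambda\eta_{i+2}$. Then (\ref{lip}) yields
\[
d(x_v,q_{v-s})\le5\Lambda^{i+2}\eta_{i+2}\le T^{-3}\qquad(0\le v\le T).
\]
Labelling $x$ by $q$ and by the value of $s$ up to $T^{-3}$, we get $N(E(i,T),T)\le\#S\,(T^3+1)$, which is a better bound. \epf

\subsection{The choice of a scale}

The next result shows that such windows always occur. It makes no assumption on the potential.

\begin{prop}\label{scale}
Let $i_0\ge i_*$, and consider the pairs $(i,T)$ with $i_0\le i\le5i_0$ and $i\le T\le\eta_i^{-n-1}$.
\begin{enumerate}
\item For every $x\in Z$, there is such a pair for which $x$ or $x_{-T}$ belongs to $E(i,T)$.
\item For every invariant probability $\mu$ on $Z$, the union of these sets $E(i,T)$ has measure at least $1-1/i_0$.
\end{enumerate}
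\end{prop}

\pf Let $(U_i)$ be any sequence of integers with $i\le U_i\le\eta_i^{-n-1}$. Then
\begin{equation}\label{doubling}
U_{i+4}\le U_i^{K^5}\quad\hbox{for some }i\in[i_0,5i_0].
\end{equation}
Otherwise, the reverse inequalities at $i=i_0,i_0+4,\dots,5i_0$ would give $\log_2U_{5i_0+4}>K^{5i_0+5}$. This is impossible, since $\log_2U_{5i_0+4}\le(n+1)K^{5i_0+4}$.

Let $\tau_i^+(x)$ (resp., $\tau_i^-(x)$) be the largest integer $T\ge0$ such that $x[0,T]$ (resp., $x[-T,0]$) contains no $\eta_i$-loop. The points of such a segment at integer times are $\eta_i$-separated, so $\tau_i^\pm(x)\le\eta_i^{-n-1}$.

1) Apply (\ref{doubling}) to $U_i=\max(i,\tau_i^+(x),\tau_i^-(x))$. For the resulting index $i$, set $T=U_i$ and $T'=T^{K^5}+1$. Both $x[0,T']$ and $x[-T',0]$ contain an $\eta_{i+4}$-loop. There are three possibilities.
\begin{itemize}
\item If $T=\tau_i^+(x)$, the first loop cannot lie in $x[0,T]$. It therefore ends after time $T$, and $x\in E(i,T)$.
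\item If $T=i$, shift the first loop forward by $T$. Its endpoints remain within $\Lambda^i\eta_{i+4}\le\delta_{i+3}$ of each other, so again $x\in E(i,T)$.
\item If $T=\tau_i^-(x)$, the second loop starts before time $-T$, and $x_{-T}\in E(i,T)$.
\end{itemize}

2) This time, apply (\ref{doubling}) to $U_i=\max(i,\tau_i^+(x))$, and define $T$ and $T'$ as before. Then $x$ belongs to the compact set
\[
Y(i,T)=\{y\in Z;\ y[0,T']\hbox{ contains an $\eta_{i+4}$-loop}\}.
\]
As in the first two cases above, $x$ satisfies property a) and has the loop ending at a time $\ge T$ required in b).

Let $Y'(i,T)$ be the set of $y\in Y(i,T)$ such that $y_{-jT'}\notin Y(i,T)$ for $1\le j\le T^3$. Its images under the time shifts by $-jT'$, for $0\le j\le T^3$, are disjoint. Hence $\mu(Y'(i,T))\le T^{-3}$.

If $x\notin Y'(i,T)$, then $x[-T^3T',0]$ contains an $\eta_{i+4}$-loop. Since $T^3T'\le T_1$, we get $x\in E(i,T)$. The exceptional points thus have measure at most
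\[
\sum_{i\ge i_0}\sum_{T\ge i}T^{-3}\le\frac1{2(i_0-2)}\le\frac1{i_0}.
\]
\epf

\subsection{Bounds that hold at all large times}

\begin{prop}\label{all}
Suppose $V\in\OO_i$ for all large $i$. Then assertions (3) and (4) of Theorem \ref{main} hold.
\end{prop}

\pf For (3), let $T$ be large, and let $i$ be the least index with $\ell:=K^i\ge\sqrt{T\log T}$. Then $\ell\le K\sqrt{T\log T}$, and $\eta:=\eta_i=2^{-\ell}$ satisfies $T+1\le\eta^{-2}$.

Let $Q$ be a maximal $\eta_{i+1}$-separated subset of $Z$, so that $\#Q\le2^{(n+1)K\ell}$. For $q,q'\in Q$, let $S(q,q')$ be a set of landmarks for the segments $x[0,T+1]$ with endpoints within $\delta_i$ of $q$ and $q'$. It has at most $2k(T+1)$ points.

Set $m=\lfloor\ell/(2\log_2\Lambda)\rfloor$. Given $x\in Z$, choose a pair $(q,q')$ that fits its endpoints. For each integer $0\le j\le T/m$, choose $s_j\in[jm-1,jm]$ and $y^j\in S(q,q')$ with $d(x_{s_j},y^j)\le5\Lambda\eta$. For $v\in[jm,(j+1)m]$,
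\[
d(x_v,y^j_{v-s_j})\le5\Lambda^{m+2}\eta\le5\Lambda^2\sqrt\eta\le T^{-3}.
\]
So the pair $(q,q')$, the points $y^j$ and the times $s_j$ up to $T^{-3}$ determine $x$ within $d_T$-distance $T^{-2}$. It follows that
\[
N_T(X)\le N(Z,T)\le2^{2(n+1)K\ell}\,(T^5)^{T/m+1}\le\exp(C\sqrt{T\log T}).
\]

For (4), let $i$ be the least index with $\eta_i\le T^{-1-\theta}$. For large $T$, the hypothesis and the graph theorem exclude all $\eta_i$-loops of duration at most $T$. Apply Corollary \ref{window} to a maximal $\eta_{i+2}$-separated set $S\subset Z$. Since $\eta_{i+2}\ge T^{-(1+\theta)K^3}$, we obtain
\[
N_T(X)\le T^{2(n+1)(1+\theta)K^3+4}\le T^{D(1+\theta)}.
\]
\epf

\section{Prevalent and generic potentials}

\subsection{Potentials of class $C^r$}

Say that $i_0$ is {\it good} for $V$ if $V\in\OO_i$ for $i_0\le i\le6i_0$. This is an open condition on $V$, and it does not involve the cohomology class.

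\begin{prop}\label{good}
If $V\in C^r(M)$ has infinitely many good indices, then assertions (1) and (2) of Theorem \ref{main} hold for every $a$ and every calibrated set.
\end{prop}

\pf Fix a calibrated set. For each $T$, let $\FF_T$ be the union of the coverings given by Proposition \ref{count}, over all $i\ge i_*$ for which that proposition applies. Since $i\le T$, we have $\#\FF_T\le T^{D-3}$. Choose one point in each member of $\FF_T$, and let $\DD_T$ consist of their lifts to $X$. Assertion (1) follows by applying Proposition \ref{scale}(1) to each good $i_0\ge i_*$.

For (2), identify $\mu$ with its projection to $Z$. Proposition \ref{scale}(2), applied along the good indices, shows that $\mu$-almost every $x$ lies in a member of $\FF_T$ for infinitely many $T$. On the other hand, the members of $\FF_T$ of measure less than $T^{-D}$ have total measure at most $T^{-2}$. By the Borel--Cantelli lemma, almost every $x$ lies in such a member for only finitely many $T$. Since the lift of a member of $\FF_T$ is contained in $B_T(z)$ for each of its points $z$, assertion (2) follows. \epf

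\noindent{\bf Proof of Theorems \ref{main} and \ref{smooth}(1):} Take the $\xi_i$ independent, and let $\xi=\sum_i\xi_i$. By (\ref{xi}), the series converges in $C^r(M)$ uniformly in the variables $t_p$, so the law of $\xi$ has compact support.

Fix $V_0\in C^r(M)$. Conditioning on the other terms of the series, Proposition \ref{random} gives $\mathbb P(V_0+\xi\notin\OO_i)\le\eta_i$ for large $i$. Hence, almost surely, $V_0+\xi\in\OO_i$ for all large $i$. The Borel set
\[
C^r(M)\cap\bigcup_j\bigcap_{i\ge j}\OO_i
\]
is therefore prevalent. Theorem \ref{main} follows from Propositions \ref{all} and \ref{good}.

The potentials with infinitely many good indices form a $G_\delta$ set that contains this prevalent set. It is therefore dense, and so residual. \epf

\subsection{Smooth potentials}

\noindent{\bf Proof of Theorem \ref{smooth}(2):} For each $r\ge2$, denote by $\xi_i^r$, $\OO_i^r$, $\eta_i^r$ and $D_r$ the objects constructed above for that value of $r$. Take all the $\xi^r_i$ independent. Choose an increasing sequence of integers $i_r\ge r$ so large that:
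\begin{enumerate}
\item[a)] Proposition \ref{random} applies for $i\ge i_r$, and $i_r$ exceeds the threshold $i_*$ for this $r$ and $\Lambda=r$;
\item[b)] the sum $\xi^r=\sum_{i_r\le i\le6i_r}\xi_i^r$ always satisfies $\|\xi^r\|_{C^r}\le2^{-r}$;
\item[c)] $\omega(T)\ge D_r$ for all $T\ge i_r$.
\end{enumerate}
The series $\xi=\sum_r\xi^r$ converges in $C^\infty(M)$, and its law has compact support. Let $\mathcal U_r=\bigcap_{i_r\le i\le6i_r}\OO_i^r$. For every $V_0\in C^\infty(M)$,
\[
\mathbb P(V_0+\xi\notin\mathcal U_r)\le\sum_{i\ge i_r}\eta_i^r\le2^{-r}.
\]
So the smooth potentials that belong to infinitely many $\mathcal U_r$ form a prevalent $G_\delta$ set, which is then residual.

Fix such a potential and a calibrated set with constant $\Lambda$. For each $r\ge\Lambda$ with $V\in\mathcal U_r$, Propositions \ref{count} and \ref{scale} apply with $i_0=i_r$. Let $\FF_T$ be the union of all the coverings obtained in this way at time $T$. Only values of $r$ with $i_r\le T$ contribute. There are at most $T$ of them, and each contributes at most $T^{D_r-3}$ sets. Thus $\#\FF_T\le T^{\omega(T)-2}$ by c). We conclude as in Proposition \ref{good}. \epf

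\subsection{Consequences and sharpness}

\begin{cor}
For $2\le r\le\infty$, there is a residual and prevalent set of potentials in $C^r(M)$ for which every calibrated set, in every cohomology class, has zero topological entropy.
\end{cor}

\pf For $r=\infty$, take $\omega(T)=\log(T+1)$. By assertion (2), every invariant probability $\mu$ satisfies $\liminf_T-\frac1T\log\mu(B_T(z))=0$ almost everywhere. The balls of any fixed radius contain $B_T(z)$ for large $T$. The formula of Brin and Katok \cite{BK} then shows that $\mu$ has zero entropy, and the variational principle completes the proof. \epf

\noindent{\bf Example 6.1: Ma\~n\'e sets}

Consider a Tonelli Lagrangian, and restrict further to the typical potentials of \cite{BC,Be}. Each class then has at most $1+b$ ergodic Mather measures, hence at most $1+b$ static classes. Every orbit of the Ma\~n\'e set calibrates a weak KAM solution defined by the Peierls barrier at a point of its $\omega$-limit set. Up to a constant, this solution depends only on the static class of that point \cite{Fa}. The Ma\~n\'e set is thus a union of at most $1+b$ calibrated sets. After increasing $D$ by $1$, Theorem \ref{main} holds for it as well.\medskip

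\noindent{\bf Example 6.2: Cantori have at least linear complexity}

Take $n=1$ and $G(x,y)=\frac12(y-x)^2$. Consider the open set of potentials such that $V''(x_*)<-2$ for some $x_*$. A minimizing configuration satisfies $2+V''(x_j)\ge0$, so it avoids a neighbourhood of $x_*$. The Mather set whose rotation number is the golden mean is then a Cantor set, semi-conjugate to that rotation \cite{AL,Mat0}.

For large $T$, two orbits in the same ball $B_T(z)$ have lifts that stay close up to time $T$. They can never pass on opposite sides of the gap containing $x_*$ during that time. Their phases are therefore not separated by the first $T$ preimages of the phase of this gap. These preimages cut the circle into arcs of length at most $C/T$. It follows that the Mather measure satisfies
\[
\mu(B_T(z))\le C/T\qquad\hbox{for all $z$ and all large }T .
\]
So assertion (2) of Theorem \ref{main} fails on an open set of potentials for every $D<1$, and the polynomial bound cannot be replaced by a subpolynomial one.

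\end{document}
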